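# Conjugacy classes in metaplectic dual groups and two-sided cells

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G'$ be a connected reductive group over $\mathbb C$. Lusztig [L6, Theorem 2.6] matched the conjugacy classes of $G'$ whose semisimple part has finite order with the two-sided cells of a monodromic affine Hecke algebra. His algebra is defined at every level $q$ which is a root of unity ($q=\exp(2\pi ie)$ in his notation). His theorem concerns only $q=1$, and it is a bijection of sets. Here we allow all levels, all reduced affine root systems and all monodromies, and we also recover the topology on the set of conjugacy classes.

The main result is Theorem 3.6. If $q$ is a root of unity, the two-sided cells at level $q$ correspond canonically to the conjugacy classes in a coset $G_q\sigma$. Here $G_q$ is the metaplectic dual group, and $\sigma$ is a pinned automorphism, trivial in the setting of [L6]. This correspondence is a homeomorphism. That is, a union of classes is Zariski closed exactly when the corresponding cells span a two-sided ideal whose specialization at $v=1$ forms a closed family as the monodromy varies. To our knowledge this is new even for $q=1$, $\sigma=1$. The key step is 2.3(a), which relates cell ideals to Lusztig–Spaltenstein induction.

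Theorem 4.5 shows that the finite Weyl group half of Lusztig's theorem is also a homeomorphism. It also treats levels $q$ of infinite order, where the cells correspond to special classes in a Kac–Moody group. This is again a homeomorphism if $|q|\ne1$. For $q$ of infinite order on the unit circle we obtain the bijection but make no topological assertion.

**0.2.** We rely on Lusztig's bijection for unipotent classes [L5] and on Bezrukavnikov's theorem that it preserves order [Be]. The construction in 1.2, 1.3 follows [L6]. Monodromic cells at level one were studied earlier in [BFO].

The group $G_q$ is that of [FL], [Mc]. For split groups and monodromy trivial on the maximal torus, its relation to metaplectic Hecke algebras goes back to Savin [Sa], and a categorical form is proved in [DLYZ]. That paper also describes twisted metaplectic Hecke categories with arbitrary monodromy through integral Weyl groups. Cells and metaplectic dual groups appear together in [SYZ].

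Statement 2.3(a) is suggested by the description of cell ideals by supports in equivariant $K$-theory [X]. Idempotence of cell ideals, used in 2.2, is a theme of [KX]. The argument in 3.5 is modelled on the description of closures of Jordan classes in [Bo], [CE], and that in 4.3 on [BG].

**0.3.** *Notation.* Algebraic groups are over $\mathbb C$, and $\mathcal A=\mathbb Z[v,v^{-1}]$. "Closed" means Zariski closed. Everything up to 4.2 also holds, with the same proofs, for the classical topology; this is used in 4.4.

In an algebra with a basis, a set of basis elements is called an *ideal* if it spans a two-sided ideal. We write $x\le y$ if every ideal containing $y$ contains $x$. The equivalence classes of this preorder are the *two-sided cells*. For a Coxeter group $\mathcal W$, let $Cell(\mathcal W)$ be the poset of cells of the Kazhdan–Lusztig basis $(c_w)$. Let $b_w\in\mathbb Z[\mathcal W]$ be the value of $c_w$ at $v=1$, so that $b_s=1+s$ for a simple reflection $s$.

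Let $\Psi$ be a reduced root system with Weyl group $W_\Psi$, and put $\hat W_\Psi=W_\Psi\ltimes\mathbb Z\Psi$. Let $\mathfrak U(\Psi)$ be the set of unipotent classes of a connected reductive group with root system $\Psi$, ordered by closure. It is functorial in $\Psi$, and $W_\Psi$ acts trivially on it. For $C\in\mathfrak U(\Psi)$, let $d(C)$ be the dimension of its Springer fibre. Let $E_{C,\rho}$ be the Springer representations, normalized so that the regular class gives the sign representation, and put $E_C=E_{C,1}$.

## 1. Two-sided cells

**1.1.** Let $Y$ be the character lattice of a maximal torus $T'$ of $G'$. Let $\Phi\subset Y$ be the set of roots, and $h'$ the coroot of $h\in\Phi$. We fix:

- an automorphism $\sigma$ of $G'$ of finite order $r$, preserving a pinning based on $T'$;
- a $\sigma$-stable lattice $\Lambda$ with $\mathbb Z\Phi\subset\Lambda\subset Y$;
- a symmetric bilinear form $B:Y\times Y\to\mathbb Q$, invariant under $\sigma$ and $W_\Phi$, such that $B(Y,\Lambda)\subset\mathbb Z$ and $Q(h):=B(h,h)/2\in\mathbb Z_{>0}$ for $h\in\Phi$.

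Invariance gives $B(y,h)=Q(h)\langle y,h'\rangle$, and $B$ is positive definite on $\mathbb Q\Phi$. Case B of [L6] is the case where $\sigma=1$, $\Lambda=\mathbb Z\Phi$, and $Q$ is the function called $\delta$ there.

Put $\underline W=W_\Phi^\sigma$ and $V=\mathbb Q\otimes Y^\sigma$. For $y\in Y$ let $\bar y\in V$ be the average of its $\sigma$-orbit. For a $\sigma$-orbit $O\subset\Phi$ put $N_O=\sum_{h\in O}h$.

We say that $O$ has type II if it contains two roots whose sum is a root. These sums then form one orbit $O^*$, said to have type III, and $N_{O^*}=N_O$. This happens only in components of type $A_{2k}$. All other orbits have type I. Let $\mathcal O$ be the set of orbits of types I and II. Whenever $O\in\mathcal O$ is given, $h$ denotes an element of $O$.

The following facts are standard [St, §1]. The $N_O$ with $O\in\mathcal O$ are pairwise non-proportional, except that $N_{-O}=-N_O$. The group $\underline W$ acts faithfully on $V$ and permutes $\mathcal O$. It contains the reflection $s_O$ given by $y\mapsto y-\langle y,h'\rangle N_O$ in type I and by $y\mapsto y-2\langle y,h'\rangle N_O$ in type II.

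Let $L=Y^\sigma\oplus\mathbb Zc$, with $\underline W$ fixing $c$. For $z\in\Lambda$ define $\theta_z\in GL(L)$ by
$$\theta_z(c)=c,\qquad \theta_z(y)=y-B(y,z)c\quad(y\in Y^\sigma).$$
It depends only on $\bar z$, and it determines $\bar z$ when $z\in\mathbb Z\Phi$. Let $W$ be the semidirect product of $\underline W$ and $\{\theta_z\}$. We call the image of $w\in W$ in $\underline W$ its *linear part*, and we use the same term for the image in $Y^\sigma$ of an element of $L$.

Let $R\subset L$ consist of the following elements, for $O\in\mathcal O$ and $m\in\mathbb Z$:
$$\chi_{O,m}=\begin{cases}N_O+mQ(h)c&\text{in type I},\\ 2N_O+mQ(h)c&\text{in type II, } m\text{ odd},\\ N_O+\tfrac m2Q(h)c&\text{in type II, } m\text{ even}.\end{cases}$$
For $\chi=\chi_{O,m}$, the element $s_\chi:=s_O\theta_{mh}$ is the reflection $y\mapsto y-\langle y,\chi'\rangle\chi$. Here $\chi'=h'$ in the first two cases, $\chi'=2h'$ in the third, and $\langle c,\chi'\rangle=0$. The group $W$ preserves $R$, since $B(N_O,z)\in Q(h)\mathbb Z$ for $z\in\Lambda$.

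Every reduced irreducible affine root system occurs as some $R$. Taking $\sigma=1$ gives the duals of the untwisted systems. Taking $\sigma\ne1$ gives $B_l^{(1)},C_l^{(1)},F_4^{(1)},G_2^{(1)}$ and $A_{2l}^{(2)}$.

We regard $R$ as a set of affine functions on $\mathbf E=\{x\in\mathrm{Hom}(L,\mathbb R);\,x(c)=1\}$. Their zero sets form a locally finite arrangement, each hyperplane coming from a single pair $\pm\chi$. Fix a base alcove whose closure contains the point vanishing on $Y^\sigma$. It determines sets $R^\pm$, simple reflections, and a length function $|w|=\sharp(R^+\cap w^{-1}R^-)$ on $W$.

**1.2.** Let $\mathcal T=\mathrm{Hom}(L,\mathbb C^*)$. For $q\in\mathbb C^*$ let $\mathcal T_q=\{\lambda\in\mathcal T;\,\lambda(c)=q\}$. For $\lambda\in\mathcal T_q$ put
$$R_\lambda=\{\chi\in R;\ \lambda(\chi)=1\},\qquad R_\lambda^+=R_\lambda\cap R^+,\qquad W_\lambda=\langle s_\chi;\ \chi\in R_\lambda\rangle .$$
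The group $W_\lambda$ fixes $\lambda$, so it preserves $R_\lambda$. By [Bou, V, §3] it acts simply transitively on the chambers cut out by $R_\lambda$, and its only reflections are the $s_\chi$ with $\chi\in R_\lambda$. It is a Coxeter group, with generators given by the chamber containing the base alcove.

Put
$$[\mu,\lambda]=\{z\in W;\ z\lambda=\mu,\ z(R_\lambda^+)=R_\mu^+\}.$$
These sets form a groupoid. Conjugation by $z\in[\mu,\lambda]$ is an isomorphism of Coxeter groups $W_\lambda\to W_\mu$. Given $\lambda$, each $w\in W$ is uniquely a product $z\tilde w$ with $z\in[w\lambda,\lambda]$ and $\tilde w\in W_\lambda$.

Let $\mathfrak H_\lambda$ be the Hecke algebra of $W_\lambda$ over $\mathcal A$. Its standard basis $(\mathfrak T_w)$ satisfies $\mathfrak T_s^2=1+(v-v^{-1})\mathfrak T_s$, and we write $(c^\lambda_w)$ for its Kazhdan–Lusztig basis. Define
$$H_q=\bigoplus_{\lambda,\mu\in\mathcal T_q}\ \bigoplus_{z\in[\mu,\lambda]}z\otimes\mathfrak H_\lambda,\qquad (z_1\otimes\xi_1)(z_2\otimes\xi_2)=z_1z_2\otimes(z_2^{-1}\xi_1z_2)\xi_2,$$
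where the product is zero unless $z_1,z_2$ are composable. For $w=z\tilde w$ put
$$\tilde T_w1_\lambda=z\otimes\mathfrak T_{\tilde w},\qquad c_{w,\lambda}=z\otimes c^\lambda_{\tilde w}.$$

This is the usual monodromic Hecke algebra. Indeed, for a simple reflection $s$ of $W$ we have
$$(\tilde T_s1_{w\lambda})(\tilde T_w1_\lambda)=\tilde T_{sw}1_\lambda+\eta\,(v-v^{-1})\tilde T_w1_\lambda,$$
where $\eta=1$ if $s\in W_{w\lambda}$ and $|sw|<|w|$, and $\eta=0$ otherwise. If $s\notin W_{w\lambda}$, this holds because $s\in[sw\lambda,w\lambda]$. If $s\in W_{w\lambda}$, then $z^{-1}sz$ is simple in $W_\lambda$, and it shortens $\tilde w$ exactly when $w^{-1}$ makes the positive root of $s$ negative. These are the relations of [L6, 1.4].

**1.3.** Let $Cell_q$ be the poset of two-sided cells of the basis $(c_{w,\lambda})$, indexed by $W\times\mathcal T_q$. By the multiplication rule, the ideals are the sets
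$$\mathcal Z=\{(z\tilde w,\lambda);\ \tilde w\in\mathcal Z_\lambda\},$$
where each $\mathcal Z_\lambda$ is an ideal of $W_\lambda$ and $z\mathcal Z_\lambda z^{-1}=\mathcal Z_\mu$ for $z\in[\mu,\lambda]$.

The group $W_\lambda$ will be a finite or affine Weyl group (3.3, 4.3), so $Cell(W_\lambda)$ is finite. An automorphism of a finite poset cannot move an element to a strictly smaller one. Therefore:

(a) *$Cell_q$ is the set of orbits of the groupoid on the pairs $(\lambda,\mathbf c)$, $\mathbf c\in Cell(W_\lambda)$. Its order is induced by the orders on the $Cell(W_\lambda)$.*

In the setting of [L6] these are the cells of [L6, 1.10]. The structure constants of $H_q$ are those of the $\mathfrak H_\lambda$. So the $a$-function of $H_q$, defined as in [L6, 1.11], takes the value $a(\mathbf c)$ on the cell of $(\lambda,\mathbf c)$.

**1.4.** At $v=1$ we identify $\tilde T_w1_\lambda$ with $w\in\mathbb Z[W]$. Then $c_{w,\lambda}$ becomes $b_{w,\lambda}=z\,b_{\tilde w}$, where $b_{\tilde w}$ is computed in $W_\lambda$. For each $\lambda$ these elements form a basis of $\mathbb C[W]$.

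For a set $\mathcal Z$ of cells, let $\mathcal I_\lambda(\mathcal Z)\subset\mathbb C[W]$ be the span of the $b_{w,\lambda}$ with $(w,\lambda)\in\mathcal Z$. We call $\mathcal Z$ *closed* if:

(i) $\mathcal Z$ is an ideal;

(ii) for each $b\in\mathbb C[W]$, the set $\{\lambda;\ b\in\mathcal I_\lambda(\mathcal Z)\}$ is closed in $\mathcal T_q$.

This definition makes no reference to unipotent classes.

## 2. Induction

**2.1.** Let $\Psi$ be a reduced root system. We make $\hat W_\Psi$ a Coxeter group by choosing an alcove. By [L5, 4.8] and [Be, Theorem 4(b)]:

(a) *There is an isomorphism of posets $C\mapsto\mathbf c_C$ from $\mathfrak U(\Psi)$ to $Cell(\hat W_\Psi)$, with $a(\mathbf c_C)=d(C)$.*

For a lower set $\mathcal C\subset\mathfrak U(\Psi)$, let $I_\Psi(\mathcal C)$ be the two-sided ideal of $\mathbb C[\hat W_\Psi]$ spanned by the $b_w$ with $w\in\mathbf c_C$, $C\in\mathcal C$.

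Let $G$ be a connected reductive group with root system $\Psi$ and simply connected derived group. Let $T$ be a maximal torus, with character lattice $X$. Write $\tilde W=W_\Psi\ltimes X=\Omega\ltimes\hat W_\Psi$, where $\Omega$ is the stabilizer of the alcove. The elements $b_{\omega w}=\omega b_w$ form a basis of $\mathbb C[\tilde W]$, and the two-sided cells of $\tilde W$ are the sets $\Omega\mathbf c_C$ [L5, 4.9]. Put $\tilde I(\mathcal C)=\mathbb C[\Omega]I_\Psi(\mathcal C)$.

By Clifford theory, the simple $\tilde W$-modules are
$$M(t,C',\rho)=\mathrm{Ind}_{W_t\ltimes X}^{\tilde W}(E_{C',\rho}\otimes t).$$
Here $t\in T$, the group $Z_G(t)$ is connected with Weyl group $W_t$, and $C'$ is a unipotent class of $Z_G(t)$. We call the $G$-class containing $C'$ the *class* of this module.

Let $J=\bigoplus_CJ_C$ be the complexified asymptotic ring of $\tilde W$. Let $\phi:\mathbb C[\tilde W]\to J$ be Lusztig's homomorphism at $v=1$ [L3], with components $\phi_C$. We use the following result of Lusztig.

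(b) *There is a bijection $M\mapsto M^\infty$ from simple $\tilde W$-modules to simple $J$-modules, such that $M$ is a composition factor of $\phi^*M^\infty$. If $M$ has class $C$, then $M^\infty$ is a $J_C$-module, and $b_wM\ne0$ for some $w\in\mathbf c_C$.*

Apart from the identification of the cell, this is [L4, 3.4], which singles out $M$ as the composition factor of $\phi^*M^\infty$ with largest $a$-value. The cell is identified as follows. By [L5, 4.2, 4.8], the simple $J_C$-modules pull back to the standard modules attached to $C$. At $v=1$ these have the composition factors of Kato's modules [K], obtained from $M(t,C',\rho)$ by replacing $E_{C',\rho}$ with the $\rho$-part of the total homology of the Springer fibre. By [BM], those factors are $M(t,C',\rho)$ and modules of strictly larger class. Induction on $d(C)$ gives the assertion. See also [ABPS].

We have $\phi_C(b_w)=0$ unless the cell of $w$ is $\ge\Omega\mathbf c_C$. So (b) implies:

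(c) *$\tilde I(\mathcal C)$ kills a simple module if and only if the class of that module is not in $\mathcal C$.*

We regard $E_C$ as a $\hat W_\Psi$-module on which $\mathbb Z\Psi$ acts trivially. Applying (b) and (c) to $M(1,C,1)$ gives:

(d) *$\mathbf c_C$ is the smallest two-sided cell containing an element $w$ with $b_wE_C\ne0$.*

Thus the bijection (a) depends only on the Coxeter group and its homomorphism to $W_\Psi$. In particular it commutes with every isomorphism of Coxeter groups that covers an isomorphism of root systems. Also, $I_\Psi(\mathcal C)$ is independent of the alcove, since two-sided ideals are stable under inner automorphisms.

**2.2.** We claim:

(a) *$\tilde I(\mathcal C)^2=\tilde I(\mathcal C)$ for every lower set $\mathcal C$.*

Let $C$ be maximal in $\mathcal C$, and put $H_C=\tilde I(\mathcal C)/\tilde I(\mathcal C-\{C\})$. By induction on $\sharp\mathcal C$ it suffices to prove $H_C^2=H_C$.

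Let $\psi:H_C\to J_C$ be the linear bijection matching the two bases. By [L3, 2.4(d)] we have $\psi(xy)=\phi_C(x)\psi(y)$ for $x,y\in H_C$. Hence $\psi(H_C^2)=\phi_C(H_C)J_C$ is a right ideal of $J_C$. Inversion in $\tilde W$ defines antiautomorphisms of $H_C$ and $J_C$ compatible with $\psi$, so this ideal is two-sided.

If it were proper, it would kill a simple $J_C$-module $M^\infty$. Since $J_C$ has a unit, $\phi_C(H_C)$ would kill $M^\infty$. Then $b_wM=0$ for all $w\in\mathbf c_C$, contrary to 2.1(b).

**2.3.** Let $\Psi_1\subset\Psi$ be a Levi subsystem, so that $\hat W_{\Psi_1}\subset\hat W_\Psi$. Let $C\in\mathfrak U(\Psi_1)$, and let $\mathrm{Ind}\,C\in\mathfrak U(\Psi)$ be the induced class [LS]. We claim:

(a) *For a lower set $\mathcal C\subset\mathfrak U(\Psi)$, the following are equivalent:*

1. *$\mathrm{Ind}\,C\in\mathcal C$;*
2. *$I_{\Psi_1}(\le C)\subset I_\Psi(\mathcal C)$;*
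3. *some element of $I_\Psi(\mathcal C)\cap\mathbb C[\hat W_{\Psi_1}]$ acts nontrivially on $E_C$.*

Let $G$ be as in 2.1, and let $G_1U$ be a parabolic subgroup whose Levi factor $G_1$ has root system $\Psi_1$. The derived group of $G_1$ is simply connected, so 2.1 and 2.2 apply to $\tilde W_1=W_{\Psi_1}\ltimes X$.

We use three known facts, valid in any connected reductive group.

- The closure of $\mathrm{Ind}\,C$ is the union of the conjugates of $\overline CU$.
- $E_C$ occurs in the restriction of $E_{\mathrm{Ind}\,C}$ to $W_{\Psi_1}$ ([LS, 3.5], [BM]).
- If $E_{C_1,\rho_1}$ occurs in the restriction of $E_{C_2,\rho_2}$, then $C_2$ meets $C_1U$ ([L2, 8.3]).

By 2.1(d), (2) implies (3). If (3) holds, then $I_\Psi(\mathcal C)$ does not kill $E_{\mathrm{Ind}\,C}$, by the second fact. So (1) holds by 2.1(c).

Assume (1). Let $M$ be a simple $\tilde W$-module killed by $\tilde I(\mathcal C)$, and let $M_1$ be a composition factor of its restriction to $\tilde W_1$. By Mackey's formula we may write $M=M(t,C',\rho)$ and $M_1=M(t,C_1',\rho_1)$ with the same $t$, where $E_{C_1',\rho_1}$ occurs in the restriction of $E_{C',\rho}$.

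Apply the third fact to the Levi subgroup $Z_{G_1}(t)$ of $Z_G(t)$. It shows that $C'$ meets $C_1'U$. If the class of $M_1$ were $\le C$, the class of $M$ would be $\le\mathrm{Ind}\,C$. It would then lie in $\mathcal C$, contradicting 2.1(c). Hence $M_1$ is killed by $\tilde I_1:=\mathbb C[\tilde W_1]I_{\Psi_1}(\le C)$.

It follows that every finite-dimensional module over $A=\mathbb C[\tilde W]/\tilde I(\mathcal C)$ is killed by a power of $\tilde I_1$. By 2.2(a) it is killed by $\tilde I_1$ itself. Now $A$ is a finite module over the central subalgebra $\mathbb C[X]^{W_\Psi}$ of $\mathbb C[\tilde W]$. By Krull's intersection theorem, $A$ embeds in the product of the finite-dimensional modules $A/\mathfrak m^kA$, where $k\ge1$ and $\mathfrak m$ runs over the maximal ideals of that subalgebra. So $\tilde I_1\subset\tilde I(\mathcal C)$. Intersecting with $\mathbb C[\hat W_\Psi]$ gives (2).

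## 3. Conjugacy classes

**3.1.** In this section $q$ is a root of unity. For $h\in\Phi$ let $n_h$ be the order of $q^{Q(h)}$, and put
$$Y_q=\{y\in Y;\ q^{B(y,z)}=1\text{ for all }z\in\Lambda\}.$$
Then $n_hh\in Y_q$ and $\langle Y_q,h'\rangle\subset n_h\mathbb Z$. The lattice $Y_q$, with roots $n_hh$ and coroots $h'/n_h$, is a root datum with Weyl group $W_\Phi$ (compare [FL], [Mc]).

Let $G=G_q$ be the corresponding pinned group, with maximal torus $T$. The automorphism $\sigma$ acts on $G$. We put
$$D=D_q=G\sigma\subset G\rtimes\mathbb Z/r .$$
Let $Conj(D)$ be the set of $G$-conjugacy classes in $D$, with the quotient topology. For $g\in D$ let $\mathcal B_g$ be the variety of Borel subgroups of $G$ normalized by $g$.

Put $S=(T^\sigma)^0$ and $T_\sigma=T/(1-\sigma)T$. Their character lattices are $\overline{Y_q}$ and $Y_q^\sigma$, both contained in $V$. The fibres of the map $T\sigma\to T_\sigma$ are the $T$-conjugacy classes. We recall some standard facts ([St, §§7, 8], [DM, §1], [Sp, II.1]).

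(a) *Each element of $D$ is conjugate to some $su$, where $s\in T\sigma$ and $u$ is unipotent in $Z_s:=Z_G(s)^0$. The group $Z_s$ is reductive with maximal torus $S$, and $Z_G(S)=T$. The variety $\mathcal B_s$ is a finite disjoint union of copies of the flag variety of $Z_s$. Each element of $\underline W$ has a $\sigma$-fixed representative in $G$.*

(b) *Let $su$ be a Jordan decomposition in a possibly disconnected reductive group with identity component $M$. The closure of the $M$-class of $su$ is the union of the classes of the $su'$, with $u'$ in the closure of the $Z_M(s)$-class of $u$.*

For a $\sigma$-orbit $O$ and $n=n_h$, the set $nO$ is an orbit of roots of $G$ of the same type. Suppose that $s\in T\sigma$ has image $\tau\in T_\sigma$. Then $s$ permutes the root spaces of $nO$ cyclically. Its power $s^{\sharp O}$ acts on them by $(nN_O)(\tau)$ in types I and II, and by $-(nN_O)(\tau)$ in type III. So the root system of $Z_s$ is
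$$\Phi_\tau=\{n_h\bar h;\ O\in\mathcal O,\ (n_hN_O)(\tau)=1\}\ \cup\ \{2n_h\bar h;\ O\text{ of type II},\ (n_hN_O)(\tau)=-1\}.$$
We deduce:

(c) *$Conj(D)$ is the set of $\underline W$-orbits of pairs $(\tau,C)$, with $\tau\in T_\sigma$ and $C\in\mathfrak U(\Phi_\tau)$. If $g$ corresponds to $(\tau,C)$, then $\dim\mathcal B_g=d(C)$.*

Indeed, suppose that $g_1\in G$ conjugates $su$ to $s'u'$. After multiplying $g_1$ by an element of $Z_{s'}$, we may assume that it normalizes $S$, hence $T$. Its image in $W_\Phi$ is then $\sigma$-fixed, and it takes the first pair to the second. The remaining assertions follow from (a).

**3.2.** Define $\epsilon\in T_\sigma$ by
$$\epsilon(y)=\prod(-1)^{\langle y,h'\rangle/n_h}\qquad(y\in Y_q^\sigma),$$
the product being over the pairs $\pm O$ of type II with $n_h$ even. This element is $\underline W$-invariant.

Consider a $\sigma$-orbit of components of type $A_{2k}$ containing orbits of type II. In suitable coordinates, these orbits have $N_O=\pm e_i$, and $\langle e_j,h'\rangle=\delta_{ij}$ when $N_O=e_i$. The orbits of type I in these components have $N_O=\pm e_i\pm e_j$. Hence:

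(a) *$\epsilon(n_hN_O)$ equals $1$ in type I and $(-1)^{n_h+1}$ in type II.*

Define a surjective $\underline W$-equivariant map
$$\pi:\mathcal T_q\to T_\sigma,\qquad \pi(\lambda)=\epsilon\cdot\lambda|_{Y_q^\sigma}.$$
The element $\theta_z$ multiplies $\lambda$ by the character $y\mapsto q^{B(y,z)}$ of $Y^\sigma$. These characters form a finite group with common kernel $Y_q^\sigma$. Duality for finite abelian groups gives:

(b) *The fibres of $\pi$ are the orbits of $\{\theta_z;\ z\in\Lambda\}$.*

**3.3.** Let $\lambda\in\mathcal T_q$ and put $\Phi_\lambda=\Phi_{\pi(\lambda)}$. We claim:

(a) *Let $O\in\mathcal O$. The set of $m$ with $\chi_{O,m}\in R_\lambda$ is nonempty if and only if $\Phi_\lambda$ contains a positive multiple $k\bar h$ of $\bar h$. In that case it is a coset of $k\mathbb Z$.*

Put $n=n_h$, $\xi=\lambda(N_O)$ and $\zeta=q^{Q(h)}$, so that $\zeta$ has order $n$. In type I the condition on $m$ is $\xi\zeta^m=1$. It is solvable exactly when $\xi^n=1$, and the solutions then form a coset of $n\mathbb Z$.

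In type II the condition is $\xi\zeta^{m/2}=1$ for even $m$, and $\xi^2\zeta^m=1$ for odd $m$.

- Even solutions exist exactly when $\xi^n=1$. They form a coset of $2n\mathbb Z$.
- If $n$ is odd, odd solutions exist exactly when $\xi^n=\pm1$, and they form a coset of $2n\mathbb Z$. When $\xi^n=1$, the even and odd solutions together form a coset of $n\mathbb Z$.
- If $n$ is even, odd solutions exist exactly when $\xi^n=-1$. They form a coset of $n\mathbb Z$.

So we get a coset of $n\mathbb Z$ if $(-1)^{n+1}\xi^n=1$, a coset of $2n\mathbb Z$ if $(-1)^{n+1}\xi^n=-1$, and no solutions otherwise. By 3.2(a), the number $(-1)^{n+1}\xi^n$ is $(nN_O)(\pi(\lambda))$. Comparison with the formula for $\Phi_\tau$ gives (a).

(b) *There is an isomorphism $W_\lambda\cong\hat W_{\Phi_\lambda}$ which preserves reflections and linear parts, and takes $\theta_{kh}$ to the translation by $k\bar h$ for each $k\bar h\in\Phi_\lambda$.*

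To see this, choose for each simple root of $\Phi_\lambda$ a hyperplane of $R_\lambda$ in the corresponding direction. These hyperplanes have a common point. So their reflections generate a group mapping isomorphically onto $W_{\Phi_\lambda}$. This group contains one reflection for each pair of opposite roots $\pm k\bar h\in\Phi_\lambda$. By (a) and the formula $s_{\chi_{O,m}}=s_O\theta_{mh}$, the other reflections of $W_\lambda$ are obtained from these by multiplying by powers of $\theta_{kh}$. This gives (b).

By (b) and 2.1 we obtain an isomorphism of posets $Cell(W_\lambda)\cong\mathfrak U(\Phi_\lambda)$ which is independent of choices. Under it, $z\in[\mu,\lambda]$ acts through its linear part. The group $W_\lambda$ fixes $\lambda$ and acts trivially on $\mathfrak U(\Phi_\lambda)$. So 1.3(a) identifies $Cell_q$ with the set of $W$-orbits of pairs $(\lambda,C)$, $C\in\mathfrak U(\Phi_\lambda)$. The $\theta_z$ act trivially on $C$. By 3.2(b) and 3.1(c):

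(c) *The map $(\lambda,C)\mapsto(\pi(\lambda),C)$ induces a bijection $Cell_q\to Conj(D)$.*

**3.4.** To compare topologies we parametrize both sides by the torus
$$\mathcal S=\mathrm{Hom}(r^{-1}Y^\sigma,\mathbb C^*),$$
whose character lattice contains $Y^\sigma$ and $\overline{Y_q}$. Choose a lift $\epsilon_1\in S$ of $\epsilon$. For $x\in\mathcal S$, let $\lambda_x\in\mathcal T_q$ agree with $x$ on $Y^\sigma$, and put $s_x=(x|_{\overline{Y_q}})\,\epsilon_1\sigma$.

The maps $x\mapsto\lambda_x$ and $x\mapsto s_x$ are finite surjections onto $\mathcal T_q$ and $S\sigma$. The image of $s_x$ in $T_\sigma$ is $\pi(\lambda_x)$. We write $R_x,W_x,\Phi_x,Z_x$ for $R_{\lambda_x},W_{\lambda_x},\Phi_{\lambda_x},Z_{s_x}$.

Let $K_x\subset\mathcal S$ be the identity component of the common kernel of the elements of $\Phi_x$. Any character of $\mathcal S$ lying in $\mathbb Q\Phi_x$ is trivial on $K_x$. So, for $y\in xK_x$, the formula for $\Phi_\tau$ and 3.3(a) give:

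(a) *$\Phi_x=\Phi_y\cap\mathbb Q\Phi_x$, and $R_x$ consists of the elements of $R_y$ whose linear part lies in $\mathbb Q\Phi_x$.*

Thus $\Phi_x$ is a Levi subsystem of $\Phi_y$. The isomorphism 3.3(b) for $y$ identifies $W_x\subset W_y$ with $\hat W_{\Phi_x}\subset\hat W_{\Phi_y}$. Similarly, $Z_x$ is the centralizer in $Z_y$ of the image of $K_x$ in $S$.

We call the sets $\Sigma=\{y\in xK_x;\ \Phi_y=\Phi_x\}$ *strata*. They partition $\mathcal S$. There are finitely many, because each $\{x;\ \Phi_x=\Psi\}$ lies in finitely many cosets of the corresponding subtorus. On a stratum, $\Phi_x,W_x,Z_x$ are constant, and we denote them by $\Phi_\Sigma,W_\Sigma,Z_\Sigma$.

**3.5.** Let $\mathcal X\subset D$ be any $G$-stable subset. Put
$$\mathcal C_x=\{C\in\mathfrak U(\Phi_x);\ s_xC\subset\mathcal X\},\qquad A_{\Sigma,C}=\{x\in\Sigma;\ C\in\mathcal C_x\}.$$
We claim:

(a) *$\mathcal X$ is closed if and only if the following holds.*

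$(*)$ *For every stratum $\Sigma$, every $C\in\mathfrak U(\Phi_\Sigma)$ and every $y\in\overline{A_{\Sigma,C}}$, the set $\mathcal C_y$ contains all classes $\le\mathrm{Ind}_{\Phi_\Sigma}^{\Phi_y}C$.*

Fix $\Sigma$ and $C$, and put $A=A_{\Sigma,C}$. Let $K\subset S$ be the connected centre of $Z_\Sigma$; it is the image of $K_x$ for $x\in\Sigma$. Put $M=Z_G(K)$. A generic cocharacter of $K$ defines a parabolic subgroup $MU$ of $G$. Both $M$ and $U$ are normalized by $S\sigma$.

For $y\in\overline\Sigma$, the group $Z_\Sigma(U\cap Z_y)$ is parabolic in $Z_y$. So the closure of $\mathrm{Ind}\,C$ is the union of the $Z_y$-conjugates of $\overline C(U\cap Z_y)$.

Suppose that $\mathcal X$ is closed. Let $x\in A$ and $u\in C$. Since $Z_x\subset M$, the element $s_xu$ fixes no nonzero vector of $\mathrm{Lie}\,U$. Its $U$-conjugacy class is therefore $s_xuU$. Thus $s_xCU\subset\mathcal X$ for all $x\in A$. Taking closures gives $s_y\overline CU\subset\mathcal X$ for $y\in\overline A$, and $(*)$ follows.

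Conversely, assume $(*)$. Let $F\subset M\sigma$ be the union of the $M$-conjugates of the sets $s_y\overline C$ with $y\in\overline A$. We first show that $F$ is closed.

Fix $x_0\in\Sigma$, and let $F_0$ be the union of the $M$-conjugates of $s_{x_0}\overline C$. By 3.1(b), $F_0$ is the closure of one $M$-class. We have $F=A'F_0$, where $A'\subset K$ is the image of $x_0^{-1}\overline A$, a closed set. The natural map
$$\nu:M\sigma\to(M/[M,M])_\sigma$$
is constant on $M$-classes, hence on $F_0$. The homomorphism $K\to(M/[M,M])_\sigma$ has finite kernel, since $K$ is central in $M$ and fixed by $\sigma$. So the variety of pairs $(k,g)\in K\times M\sigma$ with $\nu(k^{-1}g)=\nu(F_0)$ is finite over $M\sigma$. The set $F$ is the image of its closed subset defined by $k\in A'$, $k^{-1}g\in F_0$. Hence $F$ is closed.

Now $FU$ is closed and stable under conjugation by $MU$. Since $G/MU$ is complete, the union $\mathcal X_{\Sigma,C}$ of the $G$-conjugates of $FU$ is closed. It contains $s_xC$ for every $x\in A$.

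Every element of $\mathcal X_{\Sigma,C}$ is conjugate to some $g\in s_yuU$ with $y\in\overline A$ and $u\in\overline C$. The semisimple part of $g$ lies in $s_yU$, so after conjugating by $U$ we may assume that it is $s_y$. The unipotent part then lies in $u(U\cap Z_y)$. By $(*)$ we get $g\in\mathcal X$. So $\mathcal X$ is the union of the finitely many closed sets $\mathcal X_{\Sigma,C}$, which establishes (a).

**Theorem 3.6.** *Let $q$ be a root of unity, and let $(G',\sigma,\Lambda,B)$ be as in 1.1.*

(a) *There is a canonical bijection $\Delta\mapsto\mathbf c_\Delta$ from $Cell_q$ to $Conj(D_q)$.*

(b) *The value of the $a$-function on $\Delta$ is $\dim\mathcal B_g$ for $g\in\mathbf c_\Delta$. We have $\Delta\le\Delta'$ if and only if $\mathbf c_\Delta\subset\overline{\mathbf c_{\Delta'}}$.*

(c) *A set $\mathcal Z\subset Cell_q$ is closed in the sense of 1.4 if and only if $\bigcup_{\Delta\in\mathcal Z}\mathbf c_\Delta$ is closed in $D_q$. Thus 1.4 defines a topology, for which (a) is a homeomorphism.*

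Part (a) is 3.3(c). Part (b) follows from 1.3, 2.1(a) and 3.1(b),(c).

For (c), let $\mathcal X$ be the union in question, and use the notation of 3.5. Condition 1.4(i) says that each $\mathcal C_x$ is a lower set. This is also implied by $(*)$, so we may assume it. By 3.5(a), it remains to prove that 1.4(ii) is equivalent to $(*)$. As $\mathcal S\to\mathcal T_q$ is finite and surjective, we may test 1.4(ii) on $\mathcal S$.

Put $\mathcal I_x=\mathcal I_{\lambda_x}(\mathcal Z)$. Then
$$\mathcal I_x=\mathbb C[W]\,I_{\Phi_x}(\mathcal C_x),\qquad \mathcal I_x\cap\mathbb C[W_x]=I_{\Phi_x}(\mathcal C_x).$$
For $y\in\overline\Sigma$ and $C\in\mathfrak U(\Phi_\Sigma)$, statements 3.4(a) and 2.3(a) therefore give
$$I_{\Phi_\Sigma}(\le C)\subset\mathcal I_y\iff\mathrm{Ind}_{\Phi_\Sigma}^{\Phi_y}C\in\mathcal C_y.\tag{d}$$

Assume 1.4(ii). Each element of $I_{\Phi_\Sigma}(\le C)$ lies in $\mathcal I_x$ for all $x\in A_{\Sigma,C}$. It therefore lies in $\mathcal I_y$ for all $y\in\overline{A_{\Sigma,C}}$. Now (d) gives $(*)$.

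Assume $(*)$. Let $b\in\mathbb C[W]$, and let $y$ be in the closure of $\{x;\ b\in\mathcal I_x\}$. There are finitely many strata and finitely many possibilities for $\mathcal C_x$. So there are a stratum $\Sigma$ and a lower set $\mathcal C$ such that $b\in\mathbb C[W]I_{\Phi_\Sigma}(\mathcal C)$ and $y$ is in the closure of $\{x\in\Sigma;\ \mathcal C_x=\mathcal C\}$. Then $y\in\overline{A_{\Sigma,C}}$ for every $C\in\mathcal C$. By $(*)$ and (d) we have $I_{\Phi_\Sigma}(\mathcal C)\subset\mathcal I_y$, so $b\in\mathcal I_y$. The theorem is proved.

**3.7.** Take $\sigma=1$, $\Lambda=\mathbb Z\Phi$, $Q=\delta$ and $q=1$, and restrict to $\lambda$ of finite order. Then (a) and the first assertion of (b) are case B of [L6, Theorem 2.6].

Every connected component of a reductive group, with the conjugation action of the identity component, is isomorphic to some $D_1$. Indeed it contains an element preserving a pinning, and one may take $B(y,z)=\sum_h\langle y,h'\rangle\langle z,h'\rangle$. So the theorem covers conjugacy classes in disconnected groups as well.

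We have $\dim Z_G(g)=\dim S+2\dim\mathcal B_g$. Hence the sheets of $D_q$ correspond to the irreducible components of the level sets of the $a$-function on $Cell_q$.

The theorem cannot be obtained by identifying $H_q$, summand by summand and up to Morita equivalence, with the level one algebra of $G_q$. For example, take
$$G'=GL_2,\quad\sigma=1,\quad\Lambda=Y=\mathbb Z^2,\quad B=\begin{pmatrix}3&1\\1&3\end{pmatrix},\quad q=-1 .$$
Then $G_q=PGL_2\times\mathbb C^*$. For $\lambda=(1,-1)$ we have $R_\lambda=\emptyset$. The stabilizer of $\lambda$ is generated by $\theta_{(1,-1)}$ and the glide reflection $\theta_{(1,0)}s_h$, so it is the Klein bottle group. At level one for $G_q$, the corresponding stabilizer contains a reflection and retracts onto the subgroup it generates. The complex group algebra of the first group has $K_0=\mathbb Z$, while $K_0$ of the second has rank at least two.

## 4. Special conjugacy classes

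**4.1.** Regard $W_\Psi$ as a standard parabolic subgroup of $\hat W_\Psi$. We use the following known statement ([L1], [L5], [L6, 2.5]; for the order see [BV], [G]).

(a) *The intersection $\mathbf c_C\cap W_\Psi$ is nonempty if and only if $C$ is special. The map $C\mapsto\mathbf c_C\cap W_\Psi$ is an isomorphism from the poset of special classes onto $Cell(W_\Psi)$. The $a$-function of this cell is $d(C)$, and the cell contains an element $w$ with $b_wE_C\ne0$.*

By 2.1(d), this isomorphism is functorial in $\Psi$.

**4.2.** Take $\sigma=1$, $\Lambda=\mathbb Z\Phi$, $Q=\delta$ and $q=1$, so that $\mathcal T_1=T'$ and $D_1=G'$. The $c_{w,\lambda}$ with $w\in\underline W$ form the canonical basis of the algebra in case A of [L6], now with arbitrary $\lambda\in T'$. Let $\underline{Cell}$ be its set of two-sided cells. We define closed subsets as in 1.4, with $\underline W$ in place of $W$.

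The argument of 1.3 and 3.3(c), together with 4.1(a), identifies $\underline{Cell}$ with the set of *special* classes of $G'$. These are the classes whose unipotent part is special in the connected centralizer of the semisimple part. We claim:

(a) *For $\underline{\mathcal Z}\subset\underline{Cell}$, the following are equivalent:*

1. *$\underline{\mathcal Z}$ is closed;*
2. *$\underline{\mathcal Z}$ is an ideal, and the union of the closures of its classes is closed in $G'$;*
3. *$\underline{\mathcal Z}$ is the set of special classes contained in some closed $G'$-stable subset of $G'$.*

By 4.1(a), (2) implies (3). Suppose that (3) holds. By Theorem 3.6, $\underline{\mathcal Z}=\mathcal Z\cap(\underline W\times T')$ for a closed set $\mathcal Z\subset Cell_1$. Then $\mathcal I_\lambda(\underline{\mathcal Z})=\mathcal I_\lambda(\mathcal Z)\cap\mathbb C[\underline W]$, which gives (1).

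Assume (1). Let $\mathcal X$ be the union in (2), and let $\mathcal Z\subset Cell_1$ be the corresponding ideal. We check $(*)$ for $\mathcal X$. Let $y\in\overline{A_{\Sigma,C'}}$. By the definition of $\mathcal X$, there is a special class $C\ge C'$ with $y\in\overline{A_{\Sigma,C}}$.

Choose $w\in\mathbf c_C\cap W_{\Phi_\Sigma}$ with $b_wE_C\ne0$. Then $b_w\in\mathcal I_{\lambda_x}(\underline{\mathcal Z})$ for all $x\in A_{\Sigma,C}$. By (1),
$$b_w\in\mathcal I_{\lambda_y}(\underline{\mathcal Z})\subset\mathcal I_{\lambda_y}(\mathcal Z),$$
so $b_w\in I_{\Phi_y}(\mathcal C_y)$. By 2.3(a), $\mathrm{Ind}\,C\in\mathcal C_y$. Since $\mathrm{Ind}\,C'\le\mathrm{Ind}\,C$ and $\mathcal C_y$ is a lower set, $(*)$ holds. This gives (2).

**4.3.** We return to the general data of 1.1, and assume that $q$ has infinite order.

The simple roots of $R$ and their coroots form a Kac–Moody root datum on $L$, with components of affine type. Let $\mathbf G^0$ be the corresponding positively completed Kac–Moody group [Ma, Ch. 8]. Its torus is $\mathcal T$, its real roots are identified with $R$, and its imaginary roots restrict to nonzero multiples of $c$. Let $\mathcal T\mathbf U$ be its standard Borel subgroup, with $\mathbf U$ pro-unipotent.

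The stabilizer $\Omega\subset W$ of the base alcove acts on the root datum, hence on $\mathbf G^0$. Put $\mathbf G=\mathbf G^0\rtimes\Omega$. Each element of $\mathbf G$ is uniquely of the form $u\dot wb$. Here $w\in W$, $b\in\mathcal T\mathbf U$, and $u$ lies in the group generated by the root subgroups of $R^+\cap wR^-$. Let $Conj_q(\mathbf G)$ be the set of conjugacy classes of $\mathbf G$ which meet $\mathcal T_q\mathbf U$.

Let $\lambda\in\mathcal T_q$. No imaginary root is trivial at $\lambda$, and for each $O$ at most one $\chi_{O,m}$ is. So $R_\lambda$ and $W_\lambda$ are finite, and $W_\lambda$ fixes a point of $\mathbf E$. Thus $R_\lambda$ lies in the root system of a Levi subgroup of finite type. It follows that $\mathcal T$ and the root subgroups of $R_\lambda$ generate a connected reductive group $Z_\lambda$ with Weyl group $W_\lambda$. The centralizer $\mathbf U^\lambda$ of $\lambda$ in $\mathbf U$ is a maximal unipotent subgroup of $Z_\lambda$.

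We give $\mathbf U$ the projective limit of the classical topologies. We claim:

(a) *Let $\mathcal N\subset\mathcal T_q$ satisfy $R_\mu\subset R_\lambda$ for all $\mu\in\mathcal N$. There is a continuous map $\mathcal N\mathbf U\to\mathcal N\mathbf U^\lambda$ sending each element to one of its $\mathbf U$-conjugates.*

Let $\mathbf U^{(k)}$ be the height filtration, and suppose that $g\in\mu\mathbf U^\lambda\mathbf U^{(k)}$. The obstruction to $g\in\mu\mathbf U^\lambda\mathbf U^{(k+1)}$ lies in the sum of the root spaces of height $k$ not belonging to $R_\lambda$. On this sum $1-\mathrm{Ad}\,\mu^{-1}$ is invertible. So the obstruction is removed by conjugating by the exponential of a unique element of the sum, which depends continuously on $g$. These successive conjugations converge, and (a) follows.

(b) *$Conj_q(\mathbf G)$ is the set of $W$-orbits of pairs $(\lambda,C)$, where $\lambda\in\mathcal T_q$ and $C$ is a unipotent class of $Z_\lambda$.*

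By (a) with $\mathcal N=\{\lambda\}$, each class contains some $\lambda u$ with $u\in\mathbf U^\lambda$. Suppose that $g=u_1\dot wb$ conjugates $\lambda u$ to another such element $\mu u'$.

Conjugation by $\dot w$ is a homomorphism of pro-algebraic groups from $\mathcal T\mathbf U\cap\dot w^{-1}\mathcal T\mathbf U\dot w$ to $\mathcal T\mathbf U$. So conjugation by $g$ respects the Jordan decomposition of $\lambda u$, and $g\lambda g^{-1}=\mu$. Uniqueness in the Bruhat decomposition gives $\mu=w\lambda$, $u_1\in Z_\mu$ and $b\in Z_\lambda$. Thus $w$ takes the first pair to the second. The converse is clear.

Call a class *special* if $C$ is special. By 1.3(a), 4.1(a) and (b), the set $Cell_q$ is identified with the set of special classes in $Conj_q(\mathbf G)$.

**4.4.** Assume now that $|q|\ne1$, and use classical topologies throughout. Give $Conj_q(\mathbf G)$ the quotient topology from $\mathcal T_q\mathbf U$.

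Only finitely many roots take the value $1$ on a given compact subset of $\mathcal T_q$. So each $\lambda$ has a compact $W_\lambda$-stable neighbourhood $\mathcal N$ in $\mathcal T_q$ as in 4.3(a).

For $\mathcal X\subset Conj_q(\mathbf G)$, let $\mathcal X^\lambda$ be the union of the $Z_\lambda$-conjugates of those elements of $\mathcal N\mathbf U^\lambda$ whose class lies in $\mathcal X$. Using 4.3(a) and the compactness of the flag variety of $Z_\lambda$, we get:

(a) *$\mathcal X$ is closed if and only if each $\mathcal X^\lambda$ is closed in $Z_\lambda$.*

For $\mathcal Z\subset Cell_q$ put $\mathcal Z^\lambda=\mathcal Z\cap(W_\lambda\times\mathcal N)$. This is a set of cells of the algebra 4.2 for the group $Z_\lambda$. For $\mu\in\mathcal N$ we have $W_\mu\subset W_\lambda$, so $\mathcal I_\mu(\mathcal Z)$ is the direct sum of the translates $z\mathcal I_\mu(\mathcal Z^\lambda)$ with $z\in[z\lambda,\lambda]$. Condition 1.4(ii) is local on $\mathcal T_q$. Hence:

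(b) *$\mathcal Z$ is closed if and only if each $\mathcal Z^\lambda$ is closed.*

**Theorem 4.5.** (a) *The bijection from $\underline{Cell}$ to the set of special classes of $G'$ is a homeomorphism for the topology induced from $Conj(G')$.*

(b) *Let $q$ have infinite order. There is a canonical bijection from $Cell_q$ to the set of special classes in $Conj_q(\mathbf G)$. The $a$-function of the cell corresponding to $(\lambda,C)$ is $d(C)$. The order on cells is induced by the closure orders in the groups $Z_\lambda$.*

(c) *If $|q|\ne1$, the bijection in* (b) *is a homeomorphism for the classical topologies, the special classes having the induced topology.*

Part (a) is 4.2(a). Part (b) follows from 1.3, 4.1(a) and 4.3(b).

For (c), suppose first that $\mathcal Z$ is the set of special classes in a closed set $\mathcal X$. By 4.4(a) and 4.2(a), each $\mathcal Z^\lambda$ is closed. So $\mathcal Z$ is closed by 4.4(b).

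Conversely, let $\mathcal Z$ be closed. Let $\mathcal X$ consist of the classes $(\mu,C')$ with $C'\le C$ for some $(\mu,C)\in\mathcal Z$. Its special classes are those of $\mathcal Z$. Each $\mathcal X^\lambda$ is the union of the closures of the classes of $\mathcal Z^\lambda$, so it is closed by 4.4(b) and 4.2(a). By 4.4(a), $\mathcal X$ is closed.
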